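# LARGE FAMILIES OF CURVES IN ANY DIMENSION

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Linear series on a curve of small degree
3. The variety swept out by a family
4. Dimension counts on surfaces and in projective space

## 1. Introduction

This paper concerns the number of parameters on which a curve of degree $d$ and geometric genus $g$ can depend. In the plane the answer is $3d+g-1$, by the theorem of Severi and Zariski [Z], and this count is the foundation of the enumerative formula of Caporaso and Harris [CH]. It holds because the normal sheaf of a plane curve is nonspecial. On an arbitrary surface that argument fails. In $\mathbb P^r$ with $r\ge 3$, the dimension of a family of curves of high genus has little to do with the Euler characteristic of the normal bundle.

We prove an inequality that holds for every family of curves in every projective space. It implies that, when $g$ is large compared with $d$, a family with close to $g$ parameters consists of curves moving on surfaces. We give two applications. Both hold as soon as $g$ exceeds a constant multiple of $d$, whereas the possible genera go up to the order of $d^2$. The first is an exact formula for the largest dimension of a family of curves of degree $d$ and genus $g$ in $\mathbb P^r$. The second extends the theorem of Severi and Zariski to all surfaces.

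The method is elementary. Vanishing orders along a general hyperplane section attach a plane diagram to each linear series, and the Brunn–Minkowski inequality for these diagrams strengthens Clifford's theorem. We extend this to vector bundles and apply it to the normal bundle. The ground field is $\mathbb C$.

**1.1. Notation and definitions.** Put $x_+=\max(x,0)$. Constants, including those in $O(\cdot)$, depend only on $r$ and on any further data fixed in the statement. They never depend on $d$, on $g$ or on the family.

A *family of curves* of degree $d$ and genus $g$ in $\mathbb P^r$ is an irreducible variety $V$, mapping generically finitely to the Chow variety, whose general point represents an integral curve of degree $d$ and geometric genus $g$. We freely shrink $V$ and pass to finite covers. Thus we may assume that $V$ is smooth and quasi-finite over the Chow variety, and that the normalizations form a smooth family $\mathcal C\to V$ with a map $f:\mathcal C\to\mathbb P^r$.

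Let $C$ be the fiber over a general point $v\in V$, and let $x_1,\dots,x_s\in C$ be general. The *subfamily obtained by fixing $s$ points* is the closure in $V$ of the image of the component through $(v,x_1,\dots,x_s)$ of the fiber of
$$\mathcal C\times_V\cdots\times_V\mathcal C\longrightarrow(\mathbb P^r)^s .$$
For $1\le j\le r-1$, let $n_j$ be the least $s$ for which the curves of this subfamily sweep out a variety of dimension at most $j$. As we recall in 3.1,
$$n_1\ge n_2\ge\dots\ge n_{r-1},\qquad n_1+\dots+n_{r-1}=\dim V .$$
For example, $n_{r-1}$ is the number of general points of $\mathbb P^r$ through which a curve of the family can be passed.

**1.2. The inequality.**

**Theorem 1.1.** *There is a constant $c=c(r)$ such that every family of curves of degree $d$ and genus $g$ in $\mathbb P^r$ satisfies*
$$\sum_{j=1}^{r-1}\sqrt{(n_j-cd)_+}\;\le\;\sqrt g .$$

**Corollary 1.2.**

a. *For each $m\ge1$, a general curve of $V$ belongs to a subfamily of codimension at most $g/m+O(d)$ that sweeps out a variety of dimension at most $m$.*

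b. *If the curves of $V$ lie on an $n$-dimensional variety $X$ and pass through $p\ge1$ general points of it, then $g\ge(n-1)^2p-O(d)$.*

c. *If moreover $X\subset\mathbb P^{n+1}$ is a smooth hypersurface of degree $e\ge n+3$, then $g\ge\big((n-1)^2-O(1/e)\big)p$, whatever the degree of the curves.*

As an illustration, take complete intersections of surfaces of degrees $k$ and $\lambda k$ in $\mathbb P^3$, where $\lambda>1$ is fixed and $k\to\infty$. The degree $d=\lambda k^2$ is negligible, and
$$g\sim\frac{\lambda^2+\lambda}{2}\,k^3,\qquad n_1\sim\frac{3\lambda^2-3\lambda+1}{6}\,k^3,\qquad n_2\sim\frac{k^3}{6}.$$
For large $\lambda$, the difference $\sqrt g-\sqrt{n_1}$ is close to $\sqrt{3n_2}$. So the first term of the inequality is sharp, and the second is sharp up to a factor $\sqrt3$.

**1.3. The main applications.** We first describe the families with nearly $g$ parameters.

**Theorem 1.3.** *Fix $a\ge0$. There is a constant $c$ with the following property. If $g\ge cd$ and $\dim V\ge g-ad$, then $V$ is fibered by subfamilies $V_Y$ of codimension $O(d^2/g)$, each sweeping out a surface $Y$ of degree at most $d^2/g$.*

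*Let $\tilde Y$ be a resolution of a general such $Y$, let $\tilde C\subset \tilde Y$ be the proper transform of a general curve of $V_Y$, and let $\tilde R$ be the ramification divisor of $C\to\tilde Y$. Then $\tilde C^2\ge g$, and*
$$\dim V\;\le\; g-K_{\tilde Y}\cdot\tilde C-\deg\tilde R+O(d^2/g).\tag{1}$$

Next, consider nondegenerate curves in $\mathbb P^r$. Set
$$p(k)=(k-1)(d-1)-(r-1)\binom k2 .$$
This is the arithmetic genus of a curve of degree $d$ on a rational normal surface scroll that meets the rulings $k$ times. Its maximum over $k$ is Castelnuovo's bound $\pi(d,r)$.

**Theorem 1.4.** *For $r\ge4$ there is a constant $c=c(r)$ such that the following holds whenever $cd\le g\le\pi(d,r)$. Let $k$ be the least positive integer with $p(k)\ge g$. Then the largest dimension of a family of nondegenerate curves of degree $d$ and genus $g$ in $\mathbb P^r$ is*
$$g+2d-(r-3)k+r^2+2r-7 .$$
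*Exactly one irreducible family attains it, namely the family of curves on balanced rational normal scrolls that meet the rulings $k$ times.*

In particular, this number bounds the dimension of every component of the Hilbert scheme of smooth connected nondegenerate curves in the same range.

Finally, let $S\subset\mathbb P^r$ be any smooth surface, with hyperplane class $H$. For a divisor $L$ of degree $d$, the Severi variety $V_g(L)$ parametrizes the integral curves of geometric genus $g$ that are algebraically equivalent to $L$. Its expected dimension is $g-1-K_S\cdot L+p_g(S)$.

**Theorem 1.5.** *Fix $S$ and $\eta>0$. There is a constant $c$ with the following property. Suppose that $L-\eta dH$ is nef and $g\ge cd$. Then each irreducible component $V$ of $V_g(L)$ satisfies at least one of the following.*

a. *$V$ has the expected dimension, and its general curve has only nodes as singularities.*

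b. *The general curve of $V$ is the birational image of a curve $\tilde C$ on a smooth projective surface $\tilde Y$, under a generically finite morphism $\tilde Y\to S$ of degree at least $2$. The curves of $V$ that lift to $\tilde Y$ have codimension $O(d^2/g)$, and the ramification divisor of $\tilde Y\to S$ has degree $O(d^2/g)$ on $\tilde C$.*

*Remarks.* 1. With $\eta=1/\deg S$, the hypothesis holds for all positive multiples of $H$.

2. Case (b) cannot be omitted. If $\tilde Y\to S$ is étale and $p_g(\tilde Y)>p_g(S)$, the images of sufficiently ample smooth curves on $\tilde Y$ form a family of more than the expected dimension.

3. A threshold linear in $d$ is the right order. Theorem 1.4 fails for $d$ large and $g\le d-r$, since nonspecial curves then have more than $g+3d$ parameters. In Theorem 1.5, if $K_S$ is ample, the expected dimension is negative once $d$ is large and $g/d$ is small.

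4. We do not claim that the coefficient $(n-1)^2$ in Corollary 1.2 is optimal. Complete intersections give $(n-1)\,n!/2$, and for $n\ge3$ we leave the gap open.

**1.4. Earlier work.** The problem of the dimension of the Hilbert scheme of curves is discussed in [H], and lower bounds are given in [C]. Eisenbud and Harris [EH] found the largest families of given degree, with the genus left free. Scrolls appear in their answer too.

On surfaces of general type, Chiantini and Sernesi [CS] proved that Severi varieties have the expected dimension at nodal curves whose genus exceeds roughly half the arithmetic genus. That threshold is quadratic in $d$. The question whether a general curve of given genus is nodal is studied in [DS].

Curves through general points were studied by Perrin [P], and by Larson and Vogt [LV] in the Brill–Noether range. Chen, Lazarsfeld and Moretti [CLM] bound their genus from below on varieties of nonnegative Kodaira dimension, and study its asymptotics on hypersurfaces.

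Several of our tools have familiar sources. Lemma 2.4 is Castelnuovo's argument, written for vector bundles; compare the determinant lemma of Paranjape and Ramanan [PR] and the linear Kneser theorem of [HLX]. The passage from multiplication of sections to Minkowski sums follows Okounkov [O]. The deformation theory is that of [CH, Section 2].

## 2. Linear series on a curve of small degree

**2.1. Statement of results.** In this section $C$ is a smooth projective curve of genus $g\ge1$, with a map to $\mathbb P^r$ that is birational onto a curve of degree $d$. We write $H$ for the hyperplane class on $C$. Projection to a plane gives $2g-2<d^2$. A line bundle $M$ is *special* if $H^0(K_C-M)\neq0$.

**Proposition 2.1.** *Let $A_i\subset H^0(M_i)$, $1\le i\le k$, be nonzero spaces of sections of line bundles, with $M_1+\dots+M_k$ special. Let $A_1\cdots A_k$ be the span of the products. Then*
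$$\sqrt{\dim A_1\cdots A_k}\;\ge\;\sum_i\sqrt{(\dim A_i-2d)_+}\,.$$

For example, if $M$ is effective and special, then
$$\sqrt{(h^0(M)-2d)_+}+\sqrt{(h^1(M)-2d)_+}\le\sqrt g .$$
This should be compared with Clifford's inequality $h^0+h^1\le g+1$.

Now let $E$ be a vector bundle of rank $m$, and let $T\subset H^0(E)$ be a subspace that generates $E$ generically. Denote by $D(T)\subset H^0(\det E)$ the image of $\Lambda^mT$. For a subbundle $F$, put $T_F=T\cap H^0(F)$, and call $\dim T_F/\operatorname{rk}F$ the *slope* of $F$. We say that $T$ is *semistable* if no subbundle has larger slope than $E$.

Choose a subbundle $F_1$ of maximal slope, and of maximal rank among these. Repeat the construction with $E/F_1$ and $T/T_{F_1}$. This gives a filtration
$$0=F_0\subset F_1\subset\dots\subset F_k=E$$
in which the spaces $T_{F_i}/T_{F_{i-1}}\subset H^0(F_i/F_{i-1})$ are semistable, with nonincreasing slopes. The last slope is positive, so each of these spaces generates its bundle generically. List the slopes, each repeated according to the rank, as $\mu_1\ge\dots\ge\mu_m$.

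**Theorem 2.2.** *There are constants $c_m$, depending only on $m$, such that if $\det E$ is special, then*
$$\sqrt{\dim D(T)}\;\ge\;\sum_{j=1}^m\sqrt{(\mu_j-c_md)_+}\,.$$

Up to the error terms, equality holds for sums of positive powers of $\mathcal O(1)$ on a smooth plane curve.

**2.2. A general hyperplane section.** Let $\Gamma\subset C$ be a hyperplane section, general with respect to the data at hand. The monodromy of its $d$ points is the full symmetric group [ACGH, Chapter III, §1]. Hence any dimension or vanishing order defined algebraically from the fixed data, from $\Gamma$, and from a subset $B\subset\Gamma$ depends only on $\#B$. We refer to this as *uniformity*.

For a nonzero subspace $A\subset H^0(M)$ and $s\ge0$, put
$$A(-s\Gamma)=A\cap H^0(M-s\Gamma),\qquad w_A(s)=\dim A(-s\Gamma)/A(-(s+1)\Gamma).$$
Thus $w_A(s)$ is the dimension of the space of leading terms of order $s$ along $\Gamma$, and $\sum_s w_A(s)=\dim A$.

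**Lemma 2.3.** *The function $w_A$ is nonincreasing. If $M$ is special, then $w_A(s)<d$ for all $s$, and $w_A(s)=0$ for $s\ge d$.*

*Proof.* Move $\Gamma$ in a pencil $\Gamma_t=\{x=t\}$, with $\Gamma_0=\Gamma$. Since $\Gamma$ is general, the spaces $A(-s\Gamma_t)$ form subbundles of the trivial bundle with fiber $A$ near $t=0$. Any element of $A(-(s+1)\Gamma)$ therefore extends to a holomorphic family $\alpha(t)\in A$, which near $\Gamma$ has the form $(x-t)^{s+1}\beta(t)$. Then
$$\alpha'(0)=x^s\big(-(s+1)\beta(0)+x\beta'(0)\big)$$
belongs to $A(-s\Gamma)$. So every leading term of order $s+1$ is also a leading term of order $s$.

Suppose $M$ is special. A fixed nonzero section of $K_C-M$ has no zeros on $\Gamma$, so $w_A(0)$ is at most the rank of $H^0(K_C)\to H^0(K_C|_\Gamma)$. This rank is $d+1-h^0(H)<d$. The last assertion follows from $\deg M\le 2g-2<d^2$. ∎

**Lemma 2.4.** *Let $E_p$, $p\in\Gamma$, be vector spaces of dimension $m$, and let $U\subset\bigoplus E_p$ be a subspace that maps onto each $E_p$. Suppose that the dimension of the subspace $U_B$ of elements vanishing on $B\subset\Gamma$ depends only on $\#B$. Then the image of $\Lambda^mU$ in $\bigoplus\Lambda^mE_p$ has dimension at least $\min(d,\ \dim U-m+1)$.*

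*Proof.* For $\#B=i-1$ and $p\notin B$, let $e_i$ be the dimension of the image of $U_B$ in $E_p$. Then $m=e_1\ge\dots\ge e_d$ and $\sum e_i=\dim U$. For $1\le j\le m$, put $u_j=\#\{i:e_i\ge j\}$, so that $u_j\ge1$ and $\sum u_j=\dim U$.

Let $B$ have at most $\dim U-m$ points, and let $p\notin B$. Partition $B$ into sets $B_j$ with $\#B_j\le u_j-1$. The image of $U_{B_j}$ in $E_p$ has dimension at least $j$. We can therefore choose $v_j\in U_{B_j}$ successively so that $v_1(p),\dots,v_m(p)$ are independent. Then $v_1\wedge\dots\wedge v_m$ vanishes on $B$ but not at $p$. Hence any $\min(d,\dim U-m+1)$ points impose independent conditions on the image. ∎

**2.3. Proof of Proposition 2.1.** Put $D=A_1\cdots A_k$. Each $M_i$ is special, since the others are effective.

Suppose that $w_{A_i}(s_i)>0$ for all $i$. By uniformity, Lemma 2.4 applies to the direct sum of the spaces of leading terms of $A_i$ of order $s_i$. Their products are leading terms of $D$ of order $\sum s_i$. Since $w_D<d$, we obtain
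$$w_D\Big(\sum s_i\Big)-1\;\ge\;\sum_i\big(w_{A_i}(s_i)-1\big).\tag{2}$$

For a space $A$, let $\Delta_A\subset\mathbb R^2$ be the union of the rectangles $[0,s]\times[0,w_A(s)-1]$ over all $s$ with $w_A(s)>0$. This is a nonempty compact set containing exactly $\dim A$ lattice points. Its area is the number of those lattice points that lie off the axes. When the line bundle is special, Lemma 2.3 therefore gives
$$\dim A-2d\le\operatorname{area}\Delta_A\le\dim A .$$

By (2), we have $\Delta_{A_1}+\dots+\Delta_{A_k}\subset\Delta_D$. The Brunn–Minkowski inequality states that the square root of the area is superadditive under Minkowski sums of nonempty compact sets in the plane. The proposition follows. ∎

**2.4. Proof of Theorem 2.2.** We use induction on $m$. For $m=1$ take $c_1=0$. Let $m\ge2$, and assume that the constants found so far are nondecreasing. In this proof the constants in $O(d)$ depend only on $m$.

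*The unstable case.* Suppose the filtration has at least two steps. Let its pieces be $T^i=T_{F_i}/T_{F_{i-1}}$, of ranks $m_i<m$ and slopes $\nu_i$. The determinants of the bundles $F_i/F_{i-1}$ are effective and add up to $\det E$, so each is special. By induction,
$$\dim D(T^i)\ge m_i^2(\nu_i-c_{m-1}d)_+ .$$
Lifting sections to $T$ shows that $D(T)$ contains $D(T^1)\cdots D(T^k)$. Proposition 2.1 now gives the assertion, with the constant $c_{m-1}+2$.

*The semistable case.* Here we must show that
$$\dim D(T)\ge m\dim T-O(d).\tag{3}$$
We impose vanishing along a general $\Gamma$ until the space becomes either unstable or small.

Put $T_0=T$. Suppose that $T_s\subset H^0(E)$ has been defined and generates $E$ generically. Let $E_s\subset E$ be the subsheaf that agrees with $E$ off $\Gamma$ and is generated by $T_s$ at the points of $\Gamma$. It is locally free of rank $m$. Let $U_s$ and $T_{s+1}$ be the image and the kernel of $T_s\to E_s|_\Gamma$, and put $t_s=\dim U_s$. Then $m\le t_s\le md$.

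If $T_s$ is semistable and $\dim T_s>m^2d$, then
$$\dim T_{s+1}\ge\dim T_s-md>\frac{m-1}{m}\dim T_s .$$
By semistability, $T_{s+1}$ is not contained in the sections of a proper subbundle, so it generates $E$ generically and we may continue. We stop at the first index $\sigma$ for which $T_\sigma$ is unstable or has dimension at most $m^2d$. If $\sigma=0$, then (3) is trivial, so assume $\sigma\ge1$.

Write $w=w_{D(T)}$. By uniformity, $\det E_s=(\det E)(-o_s\Gamma)$ for an integer $o_s\geq 0$. Since $E_{s+1}\subset E_s(-\Gamma)$, we have $o_{s+1}\ge o_s+m$.

The space $D(T_s)$ lies in $D(T)(-o_s\Gamma)$, and its leading terms of order $o_s$ form the image of $\Lambda^mU_s$. By construction and uniformity, $U_s$ satisfies the hypotheses of Lemma 2.4. Since $w<d$, we get
$$w(o_s)\ge t_s-m+1>0\qquad(0\le s\le\sigma).$$
In particular $m\sigma\le o_\sigma<d$. As $w$ is nonincreasing,
$$\sum_{o<o_\sigma}w(o)\;\ge\; m\sum_{s=1}^{\sigma}(t_s-m)\;\ge\; m\sum_{s=0}^{\sigma-1}t_s-m^2d-md .$$
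Adding the sections that vanish to order at least $o_\sigma$, we find
$$\dim D(T)\ge m(\dim T-\dim T_\sigma)+\dim D(T_\sigma)-O(d).$$

It remains to prove (3) for $T_\sigma$. This is clear if $\dim T_\sigma\le m^2d$. Otherwise $T_\sigma$ is unstable, and it has codimension at most $md$ in the semistable space $T_{\sigma-1}$. Put $\nu=\dim T_{\sigma-1}/m$. The image of $T_{\sigma-1}$ in any quotient bundle of rank $l$ has dimension at least $l\nu$, so the image of $T_\sigma$ has dimension at least $l\nu-md$. The smallest slope of $T_\sigma$ is therefore at least $\nu-md$.

Regard $T_\sigma$ as a fixed space and apply the unstable case to it. We obtain
$$\dim D(T_\sigma)\ge m^2\nu-O(d)\ge m\dim T_\sigma-O(d),$$
as required. ∎

## 3. The variety swept out by a family

**3.1. Proof of the inequality.** Let $V$ be a family, let $v\in V$ be general, and let $f:C\to\mathbb P^r$ be the corresponding map, with ramification divisor $R$. Let $N$ be the quotient of the normal sheaf of $f$ by its torsion. It is a globally generated bundle of rank $r-1$, and
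$$\det N=K_C+(r+1)H-R .$$

We use the following fact [CH, Section 2.2 and Lemma 2.3]. For a family of curves in any smooth variety, the Kodaira–Spencer map at a general point embeds the tangent space of the family in the sections of the normal sheaf modulo torsion. Thus $T=T_vV$ is a subspace of $H^0(N)$.

By generic smoothness, the fiber that defines the subfamily obtained by fixing $x_1,\dots,x_{s-1}$ has tangent space $T(-x_1-\dots-x_{s-1})$. Let $\rho_s$ be the rank of the evaluation of this space at a further general point $x_s$. The subfamily then sweeps out a variety of dimension $\rho_s+1$. The $\rho_s$ are nonincreasing and add up to $\dim V$, and $n_j=\#\{s:\rho_s\ge j\}$. This proves the assertions of 1.1.

Let $F\subset N$ be a subbundle of rank $k$. Evaluation in $N/F$ at $x_s$ has rank at least $\rho_s-k$ on the same space. Therefore
$$\dim T/T_F\;\ge\;\sum_s(\rho_s-k)_+=\sum_{j>k}n_j .\tag{4}$$

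*Proof of Theorem 1.1.* Choose a hyperplane section $\Gamma_0$, and put
$$T'=T\cap H^0\big(N(-(r+1)\Gamma_0)\big).$$
Its codimension in $T$ is at most $(r^2-1)d$. If $T'=0$ there is nothing to prove, provided $c\ge r^2-1$. Otherwise, let $E\subset N(-(r+1)\Gamma_0)$ be the subbundle generically generated by $T'$, and let $m$ be its rank. The bundle $Q=N/E((r+1)\Gamma_0)$ is globally generated, so
$$K_C-\det E=(m-1)(r+1)H+R+\det Q$$
is effective. Thus $g\ge1$, the bundle $\det E$ is special, and $\dim D(T')\le g$.

Let $\mu_j$ be the slopes of $T'$, with $\mu_j=0$ for $j>m$, and put $z_j=(\mu_j-c_{r-1}d)_+$. Theorem 2.2 gives
$$\sum_j\sqrt{z_j}\le\sqrt g .$$

We now compare the $z_j$ with the $n_j$. If $k$ is the rank of a member of the filtration of $E$, then (4) gives
$$\sum_{j>k}\mu_j\;\ge\;\sum_{j>k}n_j-(r^2-1)d .$$
Between consecutive such ranks, the left side is linear in $k$ and the right side is convex. For $k\ge m$, the left side is zero and the right side is nonincreasing. So the inequality holds for all $k$.

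Put $c=(r-1)c_{r-1}+r^2-1$ and $y_j=(n_j-cd)_+$. Then $\sum_{j>k}z_j\ge\sum_{j>k}y_j$ for every $k$. Both sequences are nonincreasing, so for each $\tau>0$,
$$\sum_j\min(z_j,\tau)=\min_k\Big(k\tau+\sum_{j>k}z_j\Big)\;\ge\;\sum_j\min(y_j,\tau).$$
Since $\sqrt u=\frac14\int_0^\infty\min(u,\tau)\,\tau^{-3/2}d\tau$, it follows that $\sum\sqrt{y_j}\le\sum\sqrt{z_j}\le\sqrt g$. ∎

*Proof of Corollary 1.2.* In (a) we may assume $m\le r-1$. The theorem gives $m\sqrt{y_m}\le\sqrt g$. The subfamily obtained by fixing $n_m$ points has codimension
$$\sum_{s\le n_m}\rho_s=\sum_j\min(n_j,n_m)\le\sqrt{y_m}\sum_j\sqrt{y_j}+O(d)\le \frac gm+O(d).$$

In (b) we have $n_j\ge p$ for $j\le n-1$, and the assertion follows directly.

In (c), the normal sheaf of $C$ in $X$ is generically generated by sections. Its degree $2g-2-(e-n-2)d$ is therefore nonnegative. Substituting $d\le2g/(e-n-2)$ in (b) gives the result. ∎

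**3.2. The surface attached to a large family.** We need two classical estimates.

**Lemma 3.1.** *Let $C$ be as in Section 2, and let $A$ be a line bundle on it.*

a. *If $\deg A\le O(d)$, then $h^0(A)=O(d^2/g)$.*

b. *If $h^0(A)>0$ and $h^0(A)\ge g-O(d)$, then $\deg A\ge2g-O(d)$.*

*Proof.* For (a), suppose $A$ is effective. The series $|A+H|$ is birational, of degree $n=O(d)$ and of some dimension $\rho\ge\max(2,h^0(A)-1)$. Castelnuovo's bound gives
$$g\le\sum_{i\ge1}\big(n-1-i(\rho-1)\big)_+\le\frac{n^2}{2(\rho-1)} .$$
Since $g\le d^2$, this proves (a).

For (b), the theorems of Clifford and Riemann–Roch give $\deg A\ge\min\big(2h^0(A)-2,\ h^0(A)+g-1\big)$. ∎

*Proof of Theorem 1.3.* We take $g/d$ larger than each of the finitely many constants that arise. With $y_j$ as in 3.1,
$$g\ge\Big(\sum\sqrt{y_j}\Big)^2\ge\sum y_j+2y_2\ge\dim V-O(d)+2y_2 .$$
Hence $n_2=O(d)$. (If $r=2$, put $n_2=0$.) Fixing $n_2$ points gives a subfamily $W\ni v$ of codimension $O(d)$. It has positive dimension, so it sweeps out an integral surface $Y$.

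The surface $Y$ does not depend on the points chosen. Indeed, suppose that a second choice gives $W'$ and $Y'$. Since $V$ is smooth, $W\cap W'$ has dimension at least $g-O(d)>0$ at $v$. Its curves sweep out a surface contained in $Y\cap Y'$, so $Y=Y'$.

Thus $v\mapsto Y$ is a rational map from $V$ to a Chow variety of surfaces. Let $\Sigma$ be its image, and let $V_Y$ be the component through $v$ of its fiber. The subfamily $W$ is also obtained by fixing points on any of its curves near $C$, so $W\subset V_Y$. Therefore
$$\dim\Sigma=O(d),\qquad \dim V_Y\ge g-O(d),$$
and the curves of $V_Y$ cover $Y$. In particular, $Y$ is smooth at a general point of $f(C)$.

Next we improve the bound on $\dim\Sigma$. The tangent planes of $Y$ determine a line subbundle $M\subset N$, and $T_vV_Y\subset H^0(M)$. By Lemma 3.1(b), $\deg M\ge2g-O(d)$, so $\deg N/M=O(d)$. Being globally generated, $N/M$ has a filtration whose quotients are line bundles of nonnegative degree. Lemma 3.1(a) gives
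$$h^0(N/M)=O(d^2/g).$$

Since $Y$ is general in $\Sigma$, each nonzero $\xi\in T_Y\Sigma$ defines a nonzero normal vector field on the smooth locus of $Y$. The curves contained in the zero locus of some such field depend on fewer than $\dim\Sigma$ parameters. As $\dim V_Y>\dim\Sigma$, none of these fields vanishes along $f(C)$.

Now let $\theta\in T$ map to $\xi\in T_Y\Sigma$. Each curve of $V$ lies on its own surface, so the restriction of $\xi$ to $C$ is the image of $\theta$ in $N/M$. Consequently $T\cap H^0(M)$ is the kernel of the surjection $T\to T_Y\Sigma$, and
$$\dim\Sigma\le h^0(N/M)=O(d^2/g).$$

Finally, lift the curves of $V_Y$ to $\tilde Y$, and put $A=K_{\tilde Y}|_C+\tilde R$. The normal sheaf of $C\to\tilde Y$ modulo torsion is $K_C-A$, so
$$g-O(d)\le\dim V_Y\le h^0(K_C-A)=g-1-\deg A+h^0(A).$$
By Lemma 3.1(b), $\deg A\le O(d)$, and then $h^0(A)=O(d^2/g)$ by Lemma 3.1(a). Adding $\dim\Sigma$ proves (1).

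Adjunction gives $\tilde C^2\ge2g-2-K_{\tilde Y}\cdot\tilde C\ge g$. By the Hodge index theorem, $\deg Y\le d^2/\tilde C^2\le d^2/g$. ∎

## 4. Dimension counts on surfaces and in projective space

The constant in the error term $O(d^2/g)$ of Theorem 1.3 does not change when the threshold $c$ is increased. We may therefore make this error smaller than any prescribed positive multiple of $d$. Note also that $g\ge cd$ forces $d\geq 2c$.

**4.1. Proof of Theorem 1.4.** Write $\Phi=g+2d-(r-3)k+r^2+2r-7$. We have $k\ge g/d\ge c$, and the minimality of $k$ gives
$$p(k)-p(k-1)=d-1-(r-1)(k-1)>0.\tag{5}$$

*Construction of the family.* A balanced rational normal scroll in $\mathbb P^r$ is isomorphic to $\mathbb F_0$ or $\mathbb F_1$. Its automorphism group has dimension $6$, so these scrolls form an irreducible family of dimension $r^2+2r-6$. The other scrolls of degree $r-1$, including cones, have larger automorphism groups and form smaller families.

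Let $F$ be a ruling of a balanced scroll, and put $L=kH+(d-(r-1)k)F$. By (5), the coefficient of $F$ is at least $3-r$, so $L$ is ample for large $k$. On $\mathbb F_0$ and $\mathbb F_1$, the integral curves of genus $g$ in an ample class $L$, for $0\le g\le p_a(L)$, form a nonempty irreducible variety of dimension $g-1-K\cdot L$; see [T]. Here $p_a(L)=p(k)$ and $-K\cdot L=2d-(r-3)k$.

Scrolls are cut out by quadrics, so a curve of degree greater than $2(r-1)$ lies on at most one of them. We thus obtain an irreducible family of nondegenerate curves of dimension $\Phi$.

*The upper bound.* Let $V$ be any family of nondegenerate curves with $\dim V\ge\Phi$. By (5),
$$\Phi\ge g+d+\frac{2d}{r-1}.$$
Apply Theorem 1.3, taking for $\tilde Y$ the minimal resolution of the normalization of $Y$. For $c$ large, (1) gives
$$-K_{\tilde Y}\cdot\tilde C>d.\tag{6}$$
In particular $K_C-K_{\tilde Y}|_C$ is nonspecial. With $\Sigma$ as in 3.2, we get a bound with no error term:
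$$\dim V\le g-1-K_{\tilde Y}\cdot\tilde C+\dim\Sigma.\tag{7}$$

By (6), $K_{\tilde Y}+H$ is not nef. Since $H$ is nef, the cone theorem gives a $K_{\tilde Y}$-negative extremal ray on which $K_{\tilde Y}+H$ is negative. This ray is not spanned by a $(-1)$-curve, because such a curve would have degree $0$ and the resolution is minimal. So either $\tilde Y=\mathbb P^2$ with $H$ of degree at most $2$, or $\tilde Y$ is a $\mathbb P^1$-bundle whose fibers map to lines.

Suppose $\tilde Y=\mathbb P^2$. Nondegeneracy forces $H=\mathcal O(2)$ and $r\in\{4,5\}$. Write $d=2n$. We have $\dim\Sigma\le6(r+1)-9$, so (7) gives $\dim V\le g+3n+6r-4$. There are two cases.

- For $r=5$, (5) gives $2k\le n+1$, so $\Phi\ge g+3n+27$.
- For $r=4$, (5) gives $3k\le 2n+1$, so $\Phi\ge g+10n/3+16$.

In both cases $\dim V<\Phi$ for large $n$, a contradiction.

Hence $\tilde Y$ is a $\mathbb P^1$-bundle over a curve of some genus $q$. Let $F$ be a fiber, put $h=\tilde C\cdot F$, and write $e=H^2=r-1+x$, where $x\ge0$ by nondegeneracy. Then
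$$-K_{\tilde Y}\cdot\tilde C=2d-(e+2q-2)h,\qquad g\le p_a(\tilde C)=p(h)-x\binom h2+qh.\tag{8}$$
By (6) we have $qh<d$. Thus $g\le(h+1)d$, and we may assume $h>r+1$.

The rulings of $Y$ form a curve of degree $e$ and genus $q$ in the Grassmannian of lines. Its normal sheaf modulo torsion is globally generated, of rank $2r-3$ and of degree at most $(r+1)e+2q-2$. A globally generated bundle on a curve has at most $\deg+\operatorname{rk}$ independent sections. Therefore
$$\dim\Sigma\le(r+1)e+2q+2r-5 .$$
Substituting in (7), we find
$$\dim V\le\Phi+(r-3)(k-h)-x(h-r-1)-2q(h-1).\tag{9}$$

We claim that $h\ge k$. Suppose not, and put $j=k-1-h\ge0$. Then $q>0$ by (8). Moreover, (5) and (8) give
$$(r-1)\frac{j(j+1)}2\le\sum_{i=h}^{k-2}\big(d-1-(r-1)i\big)=p(k-1)-p(h)<qh .$$
If $j\ge1$, it follows that
$$(r-3)(j+1)<\frac{r-3}{r-1}\,2qh\le2q(h-1).$$
If $j=0$, the inequality $(r-3)(j+1)<2q(h-1)$ is immediate. In either case (9) gives $\dim V<\Phi$, a contradiction.

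With $h\ge k$, inequality (9) forces $\dim V=\Phi$, $h=k$ and $x=q=0$. Equality in (7) then forces $\dim\Sigma=r^2+2r-6$. So $Y$ is a balanced rational normal scroll, and $V$ dominates the family constructed above. ∎

**4.2. Proof of Theorem 1.5.** Since $L$ is nef, $|K_S\cdot L|=O(d)$. For $d$ large, $L-K_S$ is ample. By Kodaira vanishing, the curves algebraically equivalent to $L$ then form a smooth variety of dimension $p_a(L)-1-K_S\cdot L+p_g$. Also, $H^0(S,K_S)$ restricts injectively to each integral curve among them.

In the versal deformation of a reduced plane curve singularity, the equigeneric locus has codimension equal to the $\delta$-invariant [DH]. Hence
$$\dim V\ge g-1-K_S\cdot L+p_g.\tag{10}$$
Theorem 1.3 therefore applies to $V$, with $Y=S$. Comparing (1) with (10), we see that the ramification divisor $R$ of a general $f:C\to S$ has degree $O(d^2/g)$. We distinguish two cases.

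*First case.* Suppose that for general $C$ and every effective divisor $Z$ of degree $3$ on $C$,
$$h^0(f^*K_S+R+Z)=p_g .$$
The normal sheaf of $f$ modulo torsion is $N_S=K_C-f^*K_S-R$. By Riemann–Roch,
$$\dim V\le h^0(N_S)=g-1-K_S\cdot L-\deg R+p_g .$$
Together with (10), this shows that $R=0$, that $V$ has the expected dimension, and that $T_vV=H^0(N_S)$. By duality, any three points of $C$ impose independent conditions on $H^0(N_S)$.

We now argue as in [CH, Proposition 2.2]. Near a general point of $V$, each singular point of the curve moves together with all its branches. The value of a tangent vector on a branch is the velocity of the singular point, modulo the tangent line of that branch. If two branches were tangent, a section vanishing on one would vanish on the other. If three pairwise transverse branches met, a section vanishing on two would vanish on the third. Both contradict independence, so $f(C)$ is nodal and (a) holds.

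*Second case.* Otherwise, after a finite base change, we can choose on each curve a divisor $B=R+Z$ and a section
$$\sigma\in H^0(f^*K_S+B)$$
that does not come from $H^0(S,K_S)$. Here $\deg B=O(d^2/g)$.

As a rational section of $f^*K_S$, $\sigma$ lifts $C$ to the threefold $X=\mathbb P(\mathcal O_S\oplus K_S)$. The lift meets the section at infinity with multiplicity at most $\deg B$. In a fixed projective embedding of $X$, its degree therefore lies between two positive constant multiples of $d$.

Apply Theorem 1.3 to the family of lifts. We obtain a surface $Y\subset X$, which dominates $S$ because the images of the curves of $V_Y$ cover $S$. For a resolution $\phi:\tilde Y\to S$, write $K_{\tilde Y}=\phi^*K_S+R_\phi$. By (1) and (10),
$$R_\phi\cdot\tilde C=O(d^2/g).\tag{11}$$
If $\deg\phi\ge2$, this is (b). It remains to rule out $\deg\phi=1$.

In that case $Y$ is the closure of the graph of a rational $2$-form $\omega$ on $S$, which restricts to $\sigma$ on a general curve of $V_Y$. Write $\operatorname{div}\omega=P_0-P$, where $P_0$ and $P$ are effective with no common component. Since $\sigma$ does not come from a regular form, $P\ne0$. The poles of $\sigma$ are bounded by $B$, so
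$$P\cdot L\le\deg\min(f^*P_0,f^*P)+\deg B.\tag{12}$$

Take for $\tilde Y$ a sequence of point blowups of $S$ that makes the ideal $J=\mathcal I_{P_0}+\mathcal I_P$ principal. This is a resolution of the graph $Y$. At the $i$-th center, let $b_i$ be the order of the weak transform of $J$, and let $m_i$ be the multiplicity of the proper transform of $f(C)$. Then
$$\deg\min(f^*P_0,f^*P)=\sum b_im_i,\qquad R_\phi\cdot\tilde C=\sum m_i .$$

The order of $J$ at a point is at most the multiplicity of $P$ there, and orders of weak transforms do not increase under blowing up. Hence $b_i\le\deg P$. Since $L-\eta dH$ is nef, (11) and (12) give
$$\eta\,d\deg P\;\le\; P\cdot L\;\le\;\deg P\cdot O(d^2/g).$$
This is impossible when $g/d$ is sufficiently large, and the proof is complete. ∎
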